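\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{protocol}{Protocol}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\SW}{\mathcal{SW}^*}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Low}{\mathrm{Low}}
\DeclareMathOperator{\E}{\mathbb{E}}

\begin{document}
\title{On the Universality of Prices in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $n$ bidders want to divide $m$ items so as to approximately maximize welfare. A general protocol lets them exchange arbitrary messages. An iterative auction only lets them name a favorite bundle at posted prices. Nisan and Segal constructed a class of valuations on which this restriction has an exponential cost. We prove that this never happens on a \emph{convex} class, such as the submodular, XOS, subadditive, coverage, MPH-$k$ or general monotone valuations.
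\begin{itemize}
\item If a randomized protocol with $c$ bits gives an $\alpha$-approximation on a convex class, then a deterministic sequence of $(c+1)\cdot\poly(n,m,1/\varepsilon)$ bundle-price demand queries finds a lottery that gives a $(1-\varepsilon)\alpha$-approximation.
\item A fully deterministic protocol achieves the same guarantee within the same bound on bits. For two bidders, quantum protocols can also be simulated, with $c^2$ in place of $c$.
\item For two submodular bidders, beating $7/8$ by a constant requires exponential communication. The previous bound was $17/18$.
\end{itemize}
The first two results follow from a shattering dimension that determines the communication complexity of approximate welfare maximization on every convex class, up to polynomial factors and an arbitrarily small change in the ratio.
\end{abstract}

\section{Introduction}

A communication protocol can hash its inputs, sample from them, or send error-correcting encodings of them. An auction has a much smaller vocabulary: it quotes prices and asks what the bidders would buy. One should expect auctions to be weaker, and on some inputs they are exponentially weaker.

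We show that one mild hypothesis removes the difference. If averages of admissible valuations are admissible, then \emph{any approximation achievable by communication is essentially achievable by prices}. This holds for every number of bidders and every communication budget. It also holds for classes whose optimal ratio is unknown.

\subsection{Prices and Communication: Where Things Stand}

Nisan and Segal~\cite{NS06} proved that any protocol that verifies an efficient allocation must reveal supporting bundle prices. It is natural to conjecture that prices also suffice to \emph{find} a good allocation. They refuted this conjecture in~\cite{NS05}. For a certain class of valuations, two bidders can find an optimal allocation with $O(m)$ bits, but need exponentially many demand queries to improve on giving all items to one bidder. This is so even with arbitrary bundle prices.

Experience with the standard classes has been quite different. Demand queries essentially match the communication lower bounds for general valuations~\cite{BN09}, for XOS valuations~\cite{Feige09,DNS10}, and for two subadditive bidders~\cite{EFNTW19}. In each case this was learned by determining the optimal ratio, with a separate algorithm and lower bound. That approach has stalled for submodular valuations. For two such bidders, Feige and Vondr\'ak~\cite{FV10} obtain $13/17$, while Dobzinski and Vondr\'ak~\cite{DV13} rule out only ratios above $17/18$. A protocol that makes no use of prices might have beaten every auction somewhere in this gap.

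The choice of model matters. Braverman, Mao and Weinberg~\cite{BMW18} advocate communication as the complexity measure for auctions because its lower bounds cover all natural mechanisms. They also show that the model can behave unexpectedly: in one simultaneous round, finding an allocation can be easier than estimating its welfare. We ask how much the generality of the model adds once interaction is allowed.

\subsection{Universal Auctions for Welfare Maximization}

A class $\V$ of valuations is \emph{convex} if $\lambda v+(1-\lambda)v'\in\V$ for all $v,v'\in\V$ and $\lambda\in[0,1]$. A \emph{demand query} presents a bidder with prices $p:2^{[m]}\to[0,\infty]$. She names a bundle maximizing $v(S)-p(S)$, or passes if every bundle has negative utility.

\begin{theorem}\label{thm:main}
Let $\V$ be convex, $n\ge2$, $\alpha\in[1/n,1]$ and $\varepsilon\in(0,1)$. Suppose a randomized protocol with $c$ bits of communication is an $\alpha$-approximation for $n$ bidders with valuations in $\V$. Then:
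\begin{enumerate}
\item A deterministic, adaptive sequence of $(c+1)\cdot\poly(n,m,1/\varepsilon)$ demand queries finds a lottery over allocations whose expected welfare is at least $(1-\varepsilon)\alpha$ times the optimum.
\item A deterministic protocol with $(c+1)\cdot\poly(n,m,1/\varepsilon)$ bits finds a single allocation with this guarantee.
\end{enumerate}
For $n=2$, the given protocol may instead use $c$ qubits and unlimited entanglement. The conclusions then hold with $(c+1)^2$ in place of $c+1$. The polynomials do not depend on $\V$.
\end{theorem}

The proof goes through a combinatorial parameter $\dim_\beta(\V)$. When it is small, we construct a short auction (Theorem~\ref{thm:upper}). When it is large, no protocol is short (Theorem~\ref{thm:lower}). Estimating this parameter also improves the bound of~\cite{DV13}.

\begin{theorem}\label{thm:submod}
For every constant $\delta>0$, any randomized or quantum $(7/8+\delta)$-approximation for two monotone submodular bidders requires $2^{\Omega(m)}$ communication.
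\end{theorem}

\subsection{Implications and Limitations}

On a convex class, demand queries, deterministic protocols and randomized protocols have the same approximation threshold at polynomial cost. For two bidders, so do quantum protocols. Approximation gives rise to promise problems, and for general promise problems the three kinds of protocol are exponentially separated.

Theorem~\ref{thm:lower} also turns a common type of fooling set into a randomized lower bound. Ezra et al.~\cite{EFNTW19} obtain their deterministic bound for two subadditive bidders from \textsc{Equality}. Since \textsc{Equality} is easy with randomness, they introduce a new communication problem for the randomized bound. Their deterministic construction is a shattered list in our sense, so it already implies exponential randomized and quantum bounds.

Our results concern information only. The prices are determined by the public history and never need to be transmitted, but we do not compute them efficiently. They are bundle prices rather than item prices. Bidders are assumed to answer honestly. We also do not determine the optimal constant for submodular valuations.

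\subsection{Preliminaries and Roadmap}\label{sec:prelim}

A valuation is a monotone function $v:2^{[m]}\to\R_{\ge0}$. An allocation $S=(S_1,\dots,S_n)$ is a partition of $[m]$ into possibly empty bundles. For a profile $v=(v_1,\dots,v_n)$, let $\SW(v)=\max_S\sum_i v_i(S_i)$. Protocols use a blackboard, with public and private coins, and cost is the worst-case number of bits. An $\alpha$-approximation has expected welfare at least $\alpha\,\SW(v)$ on every profile.

Values are arbitrary reals, so some convention about scale is needed. We ignore the all-zero profile, and give every protocol and auction the largest power of two $W\le\max_i v_i([m])$ for free. Thus $W\le\SW(v)<2nW$.

\begin{definition}[Targets and shattering]
An \emph{$X$-target} is a pair $\xi=(S,a)$, where $S$ is an allocation and $a\in\R_{\ge0}^n$ has $\sum_i a_i=X$. Bidder $i$ \emph{meets} $\xi$ if $v_i(S_i)\ge a_i$.

A set $H$ of profiles \emph{shatters} a list of targets $\xi_1,\dots,\xi_K$ (repetitions allowed) if, for every $\sigma\in[n]^K$, there is a profile $v^\sigma\in H$ in which bidder $\sigma_k$ meets $\xi_k$ for all $k$. In particular, $H$ shatters the empty list exactly when $H\neq\emptyset$.
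\end{definition}

\begin{definition}[Welfare dimension]
Let $\Low(Y)=\{v\in\V^n:\SW(v)\le Y\}$. For $\beta\in(0,1)$, let $\dim_\beta(\V)$ be the supremum of all $K$ such that, for some $X>0$, the set $\Low(\beta X)$ shatters a list of $K$ $X$-targets. It is $0$ if there is no such list. The parameters $n$ and $m$ are implicit.
\end{definition}

In a profile of $\Low(\beta X)$, no $X$-target is met by all bidders. The dimension counts the targets on which we may nevertheless choose freely one bidder who meets it.

Section~\ref{sec:toy} illustrates the role of convexity, and Section~\ref{sec:warmup} treats two submodular bidders. Section~\ref{sec:prices} describes the auction and Section~\ref{sec:lb} outlines the lower bound. The remaining proofs are in Appendices~\ref{app:upper} and~\ref{app:lower}.

\section{Intuition for Convexity: a Toy Setting}\label{sec:toy}

Forget items, and suppose Alice and Bob must choose one of $N$ outcomes. Fix a code in $\{0,1\}^N$ of constant rate and constant relative distance, all of whose words have weight $N/2$. Alice's values form a codeword $x$, and Bob's form the complement of a codeword $y$. If $x=y$, every outcome has welfare $1$. Otherwise a constant fraction of the outcomes have welfare $2$. Sampling a few outcomes distinguishes the two cases, while a deterministic protocol needs $\Omega(N)$ bits.

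Sampling works because distinct valuations are far apart. Once averages are allowed, a valuation can move gradually from one codeword to another. We will use this freedom to create many small, harmless disagreements between the bidders, and hide one large disagreement among them. The difficulty is to ensure that the small disagreements do not combine to raise the welfare of some other outcome.

\section{Warmup: Two Submodular Bidders}\label{sec:warmup}

We first exhibit a long shattered list. As in the multi-peak functions of~\cite{DV13}, we modify a concave function of $|S|$ near many well-separated sets. We pair every peak of one bidder with an equally deep valley of the other, so that the modifications cancel. Constant-sum pairs of valuations are used in a similar way in~\cite{NS06,EFNTW19}. Write $z_+=\max\{z,0\}$.

\begin{lemma}\label{lem:submod}
Let $n=2$, let $m$ be even, and let $0<\delta\le1/8$. The class $\V$ of monotone submodular valuations has $\dim_{7/8+\delta/2}(\V)\ge\lfloor e^{2\delta^2m}\rfloor$.
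\end{lemma}

\begin{proof}
Put $b=1/4+\delta$, $u=1/2-b$ and $K=\lfloor e^{2\delta^2m}\rfloor$. By Hoeffding's inequality, two random sets of size $m/2$ share more than $bm$ items with probability at most $e^{-4\delta^2m}$. So there are sets $A_1,\dots,A_K$ of size $m/2$ whose pairwise intersections have size at most $bm$. Their complements have the same property.

Let $\chi_k(j)$ be $1$ for $j\in A_k$ and $-1$ otherwise. For $x\in[0,1]^m$, put
\[
s(x)=\frac1m\sum_j x_j,\qquad d_k(x)=\frac1m\sum_j\chi_k(j)x_j .
\]
Define a concave function $\phi$ by $\phi(0)=0$ and $\phi'(s)=2\min\{2u,(1-b-s)_+\}$. Then $\phi''=-2$ on $(b,1-b)$, and $\phi(1/2)=2u-u^2$. For $\lambda\in\{-1,1\}^K$, set
\[
F_\lambda(x)=\phi(s(x))+\sum_k\lambda_k\,(d_k(x)-b)_+^2 .
\]

Call $k$ \emph{active} at $x$ if $d_k(x)>b$. For $k\ne l$ we have $d_k+d_l\le2|A_k\cap A_l|/m\le2b$, so at most one index is active. We also always have $d_k\le s$ and $s+d_k\le1$. Hence, if $k$ is active, then $b<s<1-b$, and
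\[
m\,\partial_jF_\lambda\ge2(1-b-s)-2(d_k-b)\ge0,\qquad
m^2\,\partial_j\partial_{j'}F_\lambda=-2+2\lambda_k\chi_k(j)\chi_k(j')\le0 .
\]
Where no index is active, the same signs follow from $\phi'\ge0$ and $\phi''\le0$. Along any coordinate line, each $\partial_jF_\lambda$ is continuous and piecewise linear, so it is nonnegative and nonincreasing. Therefore $F_\lambda$ restricts to a monotone submodular set function, with $F_\lambda(\emptyset)=0$.

Give Alice $F_\lambda$. Give Bob the function $G_\lambda$ built in the same way from the complements $\bar A_k$ and the signs $-\lambda$. The statistic of $\bar S$ with respect to $\bar A_k$ equals $d_k(S)$. So for every $S$,
\[
F_\lambda(S)+G_\lambda(\bar S)=\phi(s(S))+\phi(1-s(S))\le2\phi(1/2)=(7/8+\delta/2)\cdot4u .
\]
Take $X=4u$ and $\xi_k=((A_k,\bar A_k),(2u,2u))$. If $\lambda_k=1$, then $F_\lambda(A_k)=\phi(1/2)+u^2=2u$. If $\lambda_k=-1$, then $G_\lambda(\bar A_k)=2u$. These profiles therefore shatter $\xi_1,\dots,\xi_K$.
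\end{proof}

Theorem~\ref{thm:submod} follows from Lemma~\ref{lem:submod} and Theorem~\ref{thm:lower} with $\varepsilon=\delta/8$, since $\dim_\beta$ is nondecreasing in $\beta$. For odd $m$, add a worthless item. In this example the values are monotone in $\lambda$, so one could also reduce directly from \textsc{Disjointness}. A general shattering family has no such structure.

\section{Developing Good Prices}\label{sec:prices}

\begin{theorem}\label{thm:upper}
Let $\V$ be convex, $1/(2n)\le\beta<1$, $0<\varepsilon\le1/10$ and $d=\dim_\beta(\V)<\infty$. A deterministic sequence of $(d+1)\poly(n,m,1/\varepsilon)$ demand queries finds a lottery of expected welfare at least $(1-2\varepsilon)\beta\,\SW(v)$. A deterministic protocol with $(d+1)\poly(n,m,1/\varepsilon)$ bits finds an allocation of welfare at least $(1-3\varepsilon)\beta\,\SW(v)$.
\end{theorem}

Fix a guess $X$ for the optimum. The auctioneer supposes that $\SW(v)\le\beta X$, and keeps the set $H$ of such profiles that agree with the bids so far. For each target, she predicts a bidder who does not meet it. The predictions about one bidder can be written as a price list, so one demand query tests them all. She chooses the predictions so that any mistake removes a $1/n$ fraction of the sets shattered by $H$. This potential function comes from the work of Alon, Hanneke, Holzman and Moran on partial concept classes~\cite{AHHM21}.

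Let $N=\lceil n/\varepsilon\rceil$, and let $P$ be the set of $X$-targets in which every $a_i$ is a multiple of $X/N$. Then $|P|\le n^m(N+1)^n$. We use $n$ labeled copies of each target. For a set $U$ of copies, let $\Phi(H,U)$ be the number of subsets of $U$ shattered by $H$. Let $H_{\xi,i}$ be the set of profiles in $H$ in which bidder $i$ meets $\xi$.

\begin{lemma}\label{lem:count}
If $\xi'\in U$ is a copy of $\xi$, then $\min_i\Phi(H_{\xi,i},U\setminus\{\xi'\})\le(1-1/n)\,\Phi(H,U)$.
\end{lemma}

\begin{proof}
Let $\mathcal F_i$ be the family of subsets of $U\setminus\{\xi'\}$ shattered by $H_{\xi,i}$. Every set in $\bigcup_i\mathcal F_i$ is shattered by $H$. If $A\in\bigcap_i\mathcal F_i$, then $H$ also shatters $A\cup\{\xi'\}$. So $\Phi(H,U)\ge|\bigcup_i\mathcal F_i|+|\bigcap_i\mathcal F_i|$, and
\[
\sum_i|\mathcal F_i|\le(n-1)\Big|\bigcup_i\mathcal F_i\Big|+\Big|\bigcap_i\mathcal F_i\Big|\le(n-1)\,\Phi(H,U).\qedhere
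\]
\end{proof}

\subsection{The Auction}

\begin{protocol}[Auction for the guess $X$]\label{pro:auction}
Start with $H=\Low(\beta X)$, with $U$ the set of all $n|P|$ copies, and with no recorded bids. Repeat:
\begin{enumerate}
\item If $H=\emptyset$, stop and report \emph{high}.
\item For each $\xi\in P$, take a copy $\xi'\in U$. Among the bidders $i$ for which $(\xi,i)$ is not a recorded bid, let $i(\xi)$ minimize $\Phi(H_{\xi,i},U\setminus\{\xi'\})$.
\item Ask each bidder $i$ a demand query at the prices
\[
p_i(T)=\min\{a_i:\ \xi=(S,a)\in P,\ i(\xi)=i,\ S_i=T\},\qquad \min\emptyset=\infty .
\]
\item If everyone passes, stop and report \emph{low}.
\item Otherwise, take a bidder $i$ who named a bundle $T$, and a target $\xi$ attaining $p_i(T)$. Record the bid $(\xi,i)$, replace $H$ by $H_{\xi,i}$, and delete $\xi'$ from $U$.
\end{enumerate}
Ties are broken by a fixed rule.
\end{protocol}

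\begin{lemma}\label{lem:auction}
Protocol~\ref{pro:auction} is well defined and uses at most $1+nd\ln(n|P|+1)$ rounds of queries. If it reports low, then $\SW(v)<(1+\varepsilon)X$. If it reports high, then the recorded bids determine a lottery of expected welfare at least $\beta X$.
\end{lemma}

Appendix~\ref{app:upper} proves this lemma and deduces Theorem~\ref{thm:upper} by trying a geometric sequence of guesses.

\section{Lower Bounds}\label{sec:lb}

\begin{theorem}\label{thm:lower}
Let $\V$ be convex, $\alpha\in[1/n,1]$, $0<\varepsilon\le1/10$ and $\beta=(1-4\varepsilon)\alpha$. If there is a randomized $\alpha$-approximation with $c$ bits, then
\[
\dim_\beta(\V)\le(c+1)\poly(n,m,1/\varepsilon).
\]
If $n=2$ and there is a quantum $\alpha$-approximation with $c$ qubits, then $\dim_\beta(\V)\le(c+1)^2\poly(m,1/\varepsilon)$.
\end{theorem}

Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:lower} and then Theorem~\ref{thm:upper}, both with $\varepsilon/10$ in place of $\varepsilon$.

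Here is the idea of the proof. Take profiles $v^\sigma$ that shatter $K$ targets. Each bidder receives her own distribution for every label $\sigma_k$. Her valuation is the average of $v_i^\sigma$ under the product of these distributions. If the bidders hold the same distributions, welfare is low. If, for even one $k$, every bidder is nearly sure that she is $\sigma_k$, welfare is high.

We perturb each bidder's distributions independently and slightly. The resulting product measures can be almost mutually singular, and we know nothing about how $v^\sigma$ depends on $\sigma$. However, only $n2^m$ values have to be controlled. Hypercontractivity shows that random perturbations of size $1/\poly(n,m,1/\varepsilon)$ barely change any of them, \emph{however large $K$ is}.

A protocol with far fewer than $K$ bits learns almost nothing about the perturbations in a typical coordinate. Polynomially many such steps lead from agreement to complete disagreement, so it cannot notice complete disagreement either. Appendix~\ref{app:lower} gives the proof.

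\section{Discussion and Open Problems}

On convex classes, proving a communication lower bound amounts to constructing a shattered list, and a single auction format is optimal up to the losses in Theorem~\ref{thm:main}. Three questions remain.
\begin{itemize}
\item At which $\beta$ does the dimension of the submodular valuations become superpolynomial? In particular, do \emph{item} prices reach this threshold, or can bundle prices beat the configuration LP?
\item For which classes can prices with the guarantees of Protocol~\ref{pro:auction} be computed efficiently?
\item Does the quantum part of Theorem~\ref{thm:main} extend to three or more bidders?
\end{itemize}

\appendix

\section{Further Related Work}

Counting shattered sets is the idea behind Pajor's form of the Sauer--Shelah lemma. Lemma~\ref{lem:count} is a multi-label version of the inequality used in~\cite{AHHM21}. Multi-label partial concept classes are also studied in~\cite{GMRT23}. Kane et al.~\cite{KLMY19} relate VC-type parameters to the communication needed for classification. VC dimension has been applied to maximal-in-range auctions~\cite{PSS08,DSS15}. There a set of allocations shatters items, whereas here a set of valuation profiles shatters allocations.

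Our use of convex separation to extract a lottery follows the idea of oblivious rounding~\cite{FFT16}. Lemma~\ref{lem:gap} is a multiparty relative of the gap-$\ell_\infty$ lower bounds of~\cite{SS02,BJKS04}, and uses the information method of the latter. The quantum argument is in the style of the pattern matrix method~\cite{She11}. Recent algorithmic work on submodular welfare with demand queries appears in~\cite{SW26}.

\section{Tools for the Proofs}

Besides basic information theory, we use three published facts.

\begin{fact}[Hypercontractivity; see~\cite{OD14}]\label{fact:hyper}
Let $G$ be a real multilinear polynomial, let $z$ be uniform in $\{-1,1\}^K$, and let $q\ge2$. Then $\|G(z/\sqrt{q-1})\|_q\le\|G(z)\|_2$. Consequently, by Parseval's identity, if $0\le\rho\sqrt q\le1$ then
\[
\|G(\rho z)-G(0)\|_q\le\rho\sqrt q\,\|G(z)-G(0)\|_2 .
\]
\end{fact}

\begin{fact}[\cite{LS09}]\label{fact:quantum}
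The acceptance probability of a two-party protocol with $c\ge1$ qubits and arbitrary entanglement can be written as $\langle a_x,b_y\rangle$. Here $a_x$ depends only on Alice's input, $b_y$ depends only on Bob's input, and both have Euclidean norm at most $2^{O(c)}$.
\end{fact}

\begin{fact}[\cite{NSz94}]\label{fact:degree}
Suppose a real polynomial $p$ maps $\{0,1\}^K$ into $[-1,2]$, and $p(e_k)-p(0)\ge1/5$ for every unit vector $e_k$. Then $p$ has degree $\Omega(\sqrt K)$.
\end{fact}

\section{Missing Proofs of Section~\ref{sec:prices}}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:auction}]
Every recorded bid is true: a bidder who names $T$ has $v_i(T)\ge p_i(T)=a_i$. At all times, $H$ consists of the profiles in $\Low(\beta X)$ that satisfy all recorded bids.

No pair $(\xi,i)$ is recorded twice. If all $n$ bidders were recorded for $\xi$, then every consistent profile would have optimal welfare at least $X$, and $H$ would be empty. So in Step~2, every target has both an unused copy and an unrecorded bidder.

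A recorded bidder has $H_{\xi,i}=H$, which gives the largest possible count. The minimum in Step~2 is therefore the minimum over all bidders. By Lemma~\ref{lem:count}, each recorded bid multiplies $\Phi(H,U)$ by at most $1-1/n$. Initially every shattered set has size at most $d$, so $\Phi\le(n|P|+1)^d$. While $H\ne\emptyset$, we have $\Phi\ge1$. This bounds the number of rounds.

Suppose everyone passes. Then each $\xi\in P$ is not met by $i(\xi)$. If $\SW(v)\ge(1+\varepsilon)X$, round the values in an optimal allocation down to multiples of $X/N$. Their sum is still at least $X$, and we can decrease them further until it is exactly $X$. This gives a target in $P$ met by everyone, a contradiction.

Finally, suppose $H=\emptyset$. Let $C$ be the set of all profiles in $\V^n$ that satisfy the recorded bids. It is convex and contains the true profile. Map each profile in $C$ to the vector of welfares of all $n^m$ allocations. The image is convex, and it is disjoint from the set $\{y:y_S\le\beta X\text{ for all }S\}$. A hyperplane separating these two sets has a nonzero, nonnegative normal vector. Normalizing it gives a lottery whose expected welfare is at least $\beta X$ on every profile in $C$.
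\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run Protocol~\ref{pro:auction} for $X_j=(1+\varepsilon)^{j-1}W$, for all integers $0\le j\le\log_{1+\varepsilon}(2n)$. Output the lottery of the largest guess reported high. Consider the largest $j$ with $(1+\varepsilon)X_j\le\SW(v)$. This guess is reported high, and $X_j\ge\SW(v)/(1+\varepsilon)^2\ge(1-2\varepsilon)\SW(v)$. This proves the first statement.

For the second, each answer to a query takes $m+1$ bits, and everyone can determine the prices from the history. It remains to replace the lottery by one allocation, which we do by conditional expectations. Fix the owners of the items one at a time. For each owner of the next item that has positive conditional probability, every bidder announces her conditional expected value, rounded down to a multiple of $\varepsilon\beta W/(nm)$. Choose the owner with the largest announced sum.

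Each step loses at most $\varepsilon\beta W/m$ in expected welfare, so the total loss is at most $\varepsilon\beta\,\SW(v)$. All values are below $2W$, so this stage uses $O(n^2m\log(nm/\varepsilon))$ bits.
\end{proof}

\section{Missing Proofs of Section~\ref{sec:lb}}\label{app:lower}

Fix $X>0$ and $X$-targets $\xi_k=(S^k,a^k)$ for $k\in[K]$. Suppose they are shattered by profiles $v^\sigma\in\Low(\beta X)$, where $\sigma\in[n]^K$. We must bound $K$. Call a profile \emph{poor} if $\SW\le(1+\varepsilon)\beta X$, and \emph{rich} if $\SW\ge(1-\varepsilon)X$.

\subsection{From allocation to decision}

\begin{lemma}\label{lem:test}
There is a test, using $c'=(c+1)\poly(n,1/\varepsilon)$ bits (or qubits), that never accepts a poor profile and accepts every rich profile with probability at least $0.99$.
\end{lemma}

\begin{proof}
Each bidder first says whether $v_i([m])\ge2X$ or $v_i([m])<X/(2n)$. If neither holds, she announces $\lfloor\log_2v_i([m])\rfloor$, which has $O(\log n)$ possible values. Accept if someone is in the first case, and reject if everyone is in the second. Otherwise the scale $W$ is now known.

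Run the $\alpha$-approximation $\lceil5n/\varepsilon\rceil$ times. Put $g=\varepsilon\beta X/n$. After each run, bidder $i$ announces $\min\{\lfloor v_i(S_i)/g\rfloor,\lceil2n/\varepsilon\rceil\}$. Accept if, in some run, $g$ times the announced total exceeds $(1+\varepsilon)\beta X$. Poor profiles are never accepted.

Welfare never exceeds $\SW$, so a run has welfare at least $(1-\varepsilon)\alpha\,\SW$ with probability at least $\varepsilon\alpha\ge\varepsilon/n$. Consider such a run on a rich profile. If an announcement reaches its cap, we accept. Otherwise $g$ times the total is at least $(1-\varepsilon)^2\alpha X-\varepsilon\beta X$. This exceeds $(1+\varepsilon)\beta X$, because $(1+2\varepsilon)(1-4\varepsilon)<(1-\varepsilon)^2$. So the test fails with probability at most $e^{-5}<0.01$.
\end{proof}

\subsection{Averaging and perturbing the valuations}

Given probability vectors $\theta_1,\dots,\theta_K$ on $[n]$, define
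\[
v_i[\theta_1,\dots,\theta_K]=\sum_{\sigma\in[n]^K}\Big(\prod_k\theta_k(\sigma_k)\Big)v_i^\sigma .
\]
By convexity this valuation lies in $\V$. Let $\pi_i=(1-\varepsilon)e_i+(\varepsilon/n)\mathbf 1$.

\begin{lemma}\label{lem:rich}
Suppose each bidder has an averaged valuation, formed with her own vectors. If for some $k$ every bidder $i$ uses $\pi_i$ in coordinate $k$, then the profile is rich.
\end{lemma}

\begin{proof}
Bidder $i$ puts weight at least $1-\varepsilon$ on labelings with $\sigma_k=i$. So she values $S_i^k$ at no less than $(1-\varepsilon)a_i^k$. Sum over $i$.
\end{proof}

Put $q=m+n+2$ and $R=\lceil2n^2\sqrt q/\varepsilon^2\rceil$. Neither depends on $K$.

\begin{lemma}\label{lem:smooth}
For each $k$, let $\bar\theta_k$ be a probability vector with all entries at least $\varepsilon/n$. Let $w_k\in\R^n$ have sum zero and $\|w_k\|_\infty\le1/(2R)$. Draw independent uniform signs $z_{ik}$, and give bidder $i$ the valuation $v_i[(\bar\theta_k+z_{ik}w_k)_{k}]$. The resulting profile is poor with probability at least $0.99$.
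\end{lemma}

\begin{proof}
Let $\rho=n/(2\varepsilon R)$, so that $\rho\sqrt q\le\varepsilon/(4n)$. Fix a bidder $i$ and a bundle $T$, and consider the multilinear polynomial
\[
G(z)=v_i[(\bar\theta_k+z_kw_k/\rho)_k](T).
\]
Since $\|w_k/\rho\|_\infty\le\varepsilon/n$, its arguments are probability vectors for all $z\in[-1,1]^K$. Also $0\le v_i^\sigma(T)\le\SW(v^\sigma)\le\beta X$. So $G$ takes values in $[0,\beta X]$ on this cube.

The bidder's actual value for $T$ is distributed as $G(\rho z)$. By Fact~\ref{fact:hyper} and Markov's inequality,
\[
\Pr\big[\,|G(\rho z)-G(0)|>\varepsilon\beta X/n\,\big]\le4^{-q}.
\]
There are $n2^m$ pairs $(i,T)$, and $n2^m4^{-q}<0.01$. So with probability at least $0.99$, the welfare of every allocation is within $\varepsilon\beta X$ of its welfare in the unperturbed profile. In that profile all bidders average over the same distribution of $\sigma$, so every allocation has welfare at most $\beta X$.
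\end{proof}

\subsection{Hiding one disagreement}

Let $L\ge1$ be an integer. Define a distribution $\mu$ on $\{0,\dots,L\}^n$ by drawing $t$ uniformly from $[L]$, and then each entry independently and uniformly from $\{t-1,t\}$. Under $\mu^K$, player $i$ receives the $i$th entries of $K$ independent samples.

\begin{lemma}\label{lem:gap}
Fix $y\in\{0,\dots,L\}^n$. Suppose a randomized protocol with $c'$ bits accepts with probability at most $0.05$ under $\mu^K$. Suppose also that, for every $k$, it accepts with probability at least $0.95$ when the $k$th sample is replaced by $y$. Then $K\le100\,nL^4c'$.
\end{lemma}

\begin{proof}
Let $\mathbf t=(t_1,\dots,t_K)$ be the hidden draws. Let the bit $Z_{ik}$ indicate whether player $i$ receives $t_k$ or $t_k-1$. Let $\omega$ be the public coins and $\Pi$ the transcript. The bits $Z_{ik}$ are independent given $(\mathbf t,\omega)$, so $\sum_{i,k}I(Z_{ik};\Pi\mid\mathbf t,\omega)\le c'$. Fix $k$ with
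\begin{equation}\label{eq:info}
\sum_iI(Z_{ik};\Pi\mid\mathbf t,\omega)\le c'/K .
\end{equation}

Let $\tau=(\omega,\mathbf t_{-k},\Pi)$. Write $D_x$ for the law of $\tau$ when the $k$th sample is $x$ and the others are drawn from $\mu$. Given $(\omega,\mathbf t_{-k})$, the players' remaining inputs and private coins are independent. The rectangle property of protocols therefore gives nonnegative functions $f_0,\dots,f_n$ with
\[
D_x(\tau)=f_0(\tau)\prod_if_i(x_i,\tau).
\]
(If the coins are not discrete, read these as densities.) Let $Q_t=D_{(t,\dots,t)}$, and let $M_t$ be the average of $D_x$ over $x\in\{t-1,t\}^n$. Suppressing $\tau$ and taking $0/0=0$, define
\[
b_{it}=\frac{f_i(t)-f_i(t-1)}{f_i(t)+f_i(t-1)},\qquad B_t=\sum_i|b_{it}|,\qquad \delta_t=\E_{M_t}B_t,\qquad\delta=\sum_{t=1}^L\delta_t .
\]

\emph{The biases are small.} Given $t_k=t$ and $\tau$, the two values of $Z_{ik}$ have probabilities $(1\pm b_{it})/2$. Such a bit has entropy at most $1-b_{it}^2/2$. So \eqref{eq:info} gives $\sum_{i,t}\E_{M_t}b_{it}^2\le2Lc'/K$. By Cauchy--Schwarz,
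\begin{equation}\label{eq:delta}
\delta\le L\sqrt{2nc'/K}.
\end{equation}

\emph{The laws $M_t$ are close to $Q_0$.} Wherever $M_t>0$, we have $Q_t/M_t=\prod_i(1+b_{it})$ and $Q_{t-1}/M_t=\prod_i(1-b_{it})$. Both are at least $1-B_t$. So $Q_t$ and $Q_{t-1}$ are each within total variation distance $\delta_t$ of $M_t$. By the triangle inequality,
\begin{equation}\label{eq:diag}
\TV(Q_0,M_t)\le2\delta\qquad\text{for every }t.
\end{equation}

\emph{The law $D_y$ is also close to $Q_0$.} We always have $f_i(t)\ge(1-2|b_{it}|)_+\,f_i(t-1)$. Multiplying over all $i$ and all $t\le y_i$ gives
\[
D_y\ \ge\ Q_0\prod_{t=1}^L\prod_i(1-2|b_{it}|)_+\ \ge\ Q_0\Big(1-\sum_{t=1}^L\min\{1,2B_t\}\Big).
\]
Using \eqref{eq:diag} to change measure in each summand,
\[
\TV(Q_0,D_y)\le\sum_t\E_{Q_0}\min\{1,2B_t\}\le\sum_t(2\delta_t+2\delta)=(2L+2)\delta .
\]

Under $\mu^K$, the law of $\tau$ is the average of the $M_t$. It is therefore within $(2L+4)\delta\le6L\delta$ of $D_y$. Acceptance is determined by $\tau$, so $0.9\le6L\delta$. Now \eqref{eq:delta} gives $0.81K\le72\,nL^4c'$.
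\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}[Randomized protocols]
Let $L=(n-1)R$. Let $\theta(0),\dots,\theta(L)$ walk through $\pi_1,\dots,\pi_n$ in order, taking $R$ equal steps along each segment. All entries are at least $\varepsilon/n$, and consecutive vectors differ by at most $1/R$ in each entry.

A player $i$ with input $x\in\{0,\dots,L\}^K$ forms the valuation $v_i[\theta(x_1),\dots,\theta(x_K)]$. The players then run the test of Lemma~\ref{lem:test}.

Under $\mu^K$, condition on $\mathbf t$. Lemma~\ref{lem:smooth} applies with
\[
\bar\theta_k=\tfrac12\big(\theta(t_k)+\theta(t_k-1)\big),\qquad w_k=\tfrac12\big(\theta(t_k)-\theta(t_k-1)\big).
\]
So the test accepts with probability at most $0.01$. If any sample is replaced by $y=(0,R,\dots,(n-1)R)$, the profile is rich by Lemma~\ref{lem:rich}, and the test accepts with probability at least $0.99$. Lemma~\ref{lem:gap} gives
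\[
K\le100\,n^5R^4c'=(c+1)\poly(n,m,1/\varepsilon).\qedhere
\]
\end{proof}

\begin{proof}[Quantum protocols]
Now $n=2$. Close the walk into a cycle indexed by $\mathbb Z_J$, where $J=4R$. Set $\theta(t)=\pi_1$ for $0\le t\le R$ and $\theta(t)=\pi_2$ for $2R\le t\le3R$, and interpolate linearly on the two remaining arcs. Inputs in $\mathbb Z_J^K$ define valuations as before. Let $A(x,y)$ be the acceptance probability of the test on inputs $x,y$.

Draw $t\in\mathbb Z_J^K$ and $z,z'\in\{0,1\}^K$ independently and uniformly. For $r\in\{0,1\}^K$, put
\[
p(r)=\E\,A(t+z,\ t+z'+2Rr).
\]
Conditioning on $t$, Lemma~\ref{lem:smooth} gives $p(0)\le0.01$. If $r=e_k$ and $0\le t_k<R$, then Alice uses $\pi_1$ and Bob uses $\pi_2$ in coordinate $k$. This has probability $1/4$, so Lemma~\ref{lem:rich} gives $p(e_k)\ge0.24$.

Let $h(s)=\E_tA(t,t+s)$. Write $A(x,y)=\langle a_x,b_y\rangle$ as in Fact~\ref{fact:quantum}. The Fourier coefficients of $h$ on $\mathbb Z_J^K$ satisfy $|\hat h(\gamma)|\le\|\hat a(\gamma)\|\,\|\hat b(\gamma)\|$. By Cauchy--Schwarz and Parseval's identity, $\sum_\gamma|\hat h(\gamma)|\le2^{O(c')}$. Since $p(r)=\E\,h(z'-z+2Rr)$, we have
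\[
p(r)=\sum_{\gamma\in\mathbb Z_J^K}\hat h(\gamma)\prod_k\cos^2\!\Big(\frac{\pi\gamma_k}{J}\Big)(-1)^{\gamma_kr_k}.
\]
Each nonzero $\gamma_k$ contributes a factor of absolute value at most $1-4/J^2$. So for a suitable $\ell=O(J^2c')$, deleting the terms in which $\gamma$ has more than $\ell$ nonzero entries changes $p$ by at most $0.01$ everywhere.

The real part of what remains is a polynomial $\tilde p$ of degree at most $\ell$ in $r$. It maps $\{0,1\}^K$ into $[-0.01,1.01]$, and $\tilde p(e_k)-\tilde p(0)\ge0.21$ for every $k$. By Fact~\ref{fact:degree},
\[
K=O(\ell^2)=O(R^4c'^2)=(c+1)^2\poly(m,1/\varepsilon).\qedhere
\]
\end{proof}

\end{document}
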